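\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amssymb,amsmath}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\Hy}{\mathbb H}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\om}{\Omega}
\newcommand{\lm}{\lambda}
\newcommand{\ve}{\varepsilon}
\newcommand{\re}{\operatorname{Re}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Harnack inequalities for arbitrary cone angles]{Sharp Harnack inequalities and quantization for conformal metrics of constant scalar curvature with arbitrary cone angles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Schoen's $\sup\times\inf$ inequality for the Yamabe equation on every admissible Euclidean polyhedron of dimension $n\ge3$, with no restriction on the cone angles or on the singular strata. Every solution has universally bounded local energy and is comparable to a constant plus a bounded number of bubbles of one height. Along an edge of angle $2\pi\beta$ we determine the blow up pattern. The concentrated volume is always $\beta$ times that of the sphere, and non-simple blow up occurs only for integer $\beta$, with $\beta$ bubbles on a regular polygon. The proof includes a classification of entire solutions, which settles a conjecture of Akutagawa and Mondello. In contrast with the case of surfaces, the inequality fails for variable curvature as soon as $\beta>1$.
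\end{abstract}

\maketitle
\noindent{\bf Keywords}: conformal metrics, conical singularities, $\sup\times\inf$ inequalities, Yamabe equation, quantization, non-simple blow up.

\section{Introduction}

Let $n\ge3$. The model of a flat metric with a conical singularity of order $\alpha>-1$, or of angle $2\pi\beta$ with $\beta=1+\alpha$, is
\[
g_\beta=|dy|^2+\beta^2|z|^{2\alpha}|dz|^2=|dy|^2+dr^2+r^2d\theta^2,\qquad (y,z)\in\R^{n-2}\times\mathbb C .
\]
Here $w=z^\beta=re^{i\theta}$ and $\theta\in\R/2\pi\beta\mathbb Z$. We call this space $X_\beta$, and $\Sigma=\{r=0\}$ its edge.

In general several edges meet along strata of higher codimension. A \emph{Euclidean polyhedron} is a connected, locally finite complex $X$ of Euclidean simplices glued by isometries, with its length distance $d$. Following \cite{EF}, it is \emph{admissible} of dimension $n$ if every simplex is a face of an $n$-simplex and the $(n-2)$-skeleton does not disconnect any connected open set. Examples are $X_\beta$, all piecewise flat manifolds, and Euclidean buildings. Throughout the paper
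\[
p=\frac{n+2}{n-2},\qquad a=\frac{n-2}2,\qquad \kappa=n(n-2),
\]
and $\om\subset X$ is open and connected. The conformal factor $u^{4/(n-2)}$ gives a metric of scalar curvature $4n(n-1)$ with the same cone angles when
\begin{equation}\label{Y}
-\Delta u=\kappa u^p\quad\text{in }\om .
\end{equation}
A \emph{solution} is a positive continuous function $u\in W^{1,2}_{\rm loc}(\om)$ which satisfies \eqref{Y} against all compactly supported Lipschitz test functions. We set
\[
U_{\ve,q}(x)=\Big(\frac{\ve}{\ve^2+d(x,q)^2}\Big)^a,\qquad \Lambda=\int_{\R^n}\frac{dx}{(1+|x|^2)^n},
\]
and write $f\asymp g$ if $C^{-1}g\le f\le Cg$.

On a surface the counterpart of \eqref{Y} is $-\Delta u=2|z|^{2\alpha}Ke^u$, and the basic a priori estimate is $\sup u+\inf u\le C$. For $\alpha=0$ it is due to Shafrir \cite{S} and to Brezis, Li and Shafrir \cite{BLS}; see \cite{B} for $\alpha<0$. Angles larger than $2\pi$ resisted much longer. The estimate was known under a bound on the boundary oscillation \cite{BCLT}, or with $u(0)$ in place of $\sup u$ \cite{T}. It was proved in full only recently, by Bartolucci and Cosentino \cite{BC}, for positive Lipschitz $K$. The other main results of the local theory on surfaces are the classification of entire solutions \cite{PT}, the quantization of the mass \cite{BT1}, and the description of non-simple blow up \cite{KL,BT2}.

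For $n\ge3$ the corresponding estimate on domains of $\R^n$ is Schoen's inequality $\sup u\cdot\inf u\le C$, see \cite{Sch,CL,LZ1}. It was extended to smooth metrics in dimensions $3$ and $4$ in \cite{LZ2}. On singular spaces the existence of Yamabe minimizers was studied in \cite{ACM}. When all angles are at most $2\pi$ there is an Obata theorem \cite{M,AM}, and on orbifolds the blow up analysis can be done in a smooth local cover \cite{JV}. These tools are not available for angles larger than $2\pi$. The curvature then has a negative singular part, and solutions may have unbounded gradient. As far as we know, none of the four results on surfaces just recalled had an analogue in this range. We prove all four.

Our main result is the Harnack inequality, in every dimension and for every polyhedral singularity.

\begin{theorem}\label{thm:H}
Let $X$ be an admissible Euclidean polyhedron of dimension $n\ge3$ and let $\om_0\Subset\om$ be open and nonempty. There is $C=C(X,\om,\om_0)$ such that every solution of \eqref{Y} satisfies
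\begin{equation}\label{H}
\Big(\sup_{\om_0}u\Big)\cdot\Big(\inf_{\om_0}u\Big)\le C,\qquad \int_{\om_0}\big(|\nabla u|^2+u^{p+1}\big)\le C .
\end{equation}
\end{theorem}

Nothing is assumed about the energy or the boundary values. If $X$ is a cone with vertex $q$, the functions $U_{\ve,q}$ are solutions. They show that the power of the infimum cannot be lowered.

The usual proofs of Schoen's inequality rest on the classification of entire solutions, which is not known on a general cone. Our proof uses neither classification nor blow up. The one symmetry that every cone has is the inversion about its vertex, and we move spheres centred there, as in \cite{LZhu,LZ1} and, on surfaces, in \cite{BLS,BCLT,T}. The point is that the solution is \emph{stable} inside the sphere at which the procedure stops. It therefore obeys a universal bound there. Outside that sphere it obeys a lower bound, and this bound exactly compensates for the degeneration of the Harnack constant near the vertex. An induction on the strata finishes the proof.

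The inequality can be upgraded to a two-sided description of all solutions, in the spirit of Li's estimate on surfaces \cite{Li}.

\begin{theorem}\label{thm:P}
In the setting of Theorem \ref{thm:H} there are $C$ and $N$ with the following property. Let $u$ be a solution of \eqref{Y} and define $\ve$ by $\ve^a=\inf_{\om_0}u$. Then there are points $x_1,\dots,x_k$, $0\le k\le N$, in a fixed compact subset of $\om$, such that
\[
C^{-1}u\le \ve^a+\sum_{i=1}^kU_{\ve,x_i}\le Cu\quad\text{in }\om_0 .
\]
\end{theorem}

Along an edge we can say how many bubbles there are and where they lie. A sequence $u_j$ \emph{blows up at} $q$ if $u_j(x_j)\to\infty$ for some $x_j\to q$.

\begin{theorem}\label{thm:Q}
Let $\beta>0$ and let $u_j$ be solutions of \eqref{Y} in $\om\subset X_\beta$ which blow up at $q\in\om\cap\Sigma$. Along a subsequence there is a ball $B$ centred at $q$ such that
\[
u_j^{p+1}\rightharpoonup\beta\Lambda\,\delta_q\quad\text{in }B .
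\]
Moreover, there are $\ve_j\to0$ for which one of the following holds in $B$, with constants independent of $j$.
\begin{itemize}
\item[(i)] $u_j\asymp U_{\ve_j,y_j}$, where $y_j\in\Sigma$ and $y_j\to q$.
\item[(ii)] $\beta$ is an integer and $u_j\asymp\sum_{l=1}^\beta U_{\ve_j,x_j^l}$. Here $x_j^l$ is at distance $o(r_j)$ from the point $(y_j,r_j,\theta_j+2\pi l)$, where $y_j\to q$, $r_j\to0$ and $r_j/\ve_j\to\infty$.
\end{itemize}
\end{theorem}

In case (ii), moving spheres force the bubbles onto one circle around the edge. The Green function is convex along that circle, and this leaves a single balanced configuration. In case (i) we need to know the entire solutions.

\begin{theorem}\label{thm:L}
Let $\beta>0$. The solutions of \eqref{Y} on the whole of $X_\beta$ are exactly the functions
\[
u(y,z)=\Big(\frac{\ve}{\ve^2+|y-y_0|^2+|z^\beta-w_0|^2}\Big)^a,\qquad \ve>0,\quad y_0\in\R^{n-2},\quad w_0\in\mathbb C,
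\]
where $w_0=0$ unless $\beta\in\N$. In particular $\int_{X_\beta}u^{p+1}=\beta\Lambda$.
\end{theorem}

These functions show that both cases of Theorem \ref{thm:Q} occur. For $\beta=1$ Theorem \ref{thm:L} is due to Caffarelli, Gidas and Spruck \cite{CGS}. For $\beta<1$ and finite energy see \cite{M,AM}. When $\beta>1$ the boundary terms at the edge in Obata's identity may diverge, and we argue differently. After a reduction to two variables we form a quotient $F$ of two solutions of the linearized equation. For the functions above, $F$ is the constant $w_0$. If $F$ is not constant, its real part has more critical points than its growth at the edge allows. Index counts of this type go back to Hopf; see \cite{Al,Mi} for their use in planar elliptic problems.

Let $\mathbb S^n_\beta$ be the edge-cone sphere, the completion of $X_\beta$ in the metric $4(1+|y|^2+r^2)^{-2}g_\beta$. Akutagawa and Mondello \cite{AM} proved that it has no Yamabe minimizer if $\beta\ge2$, and conjectured the same for $1<\beta<2$. Positive critical points of the Yamabe functional are bounded \cite{ACM}, hence continuous, so Theorem \ref{thm:L} applies to them. Since the Yamabe constant of $\mathbb S^n_\beta$ is at most $Y(\mathbb S^n)$, we obtain the following.

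\begin{corollary}
Every positive critical point of the Yamabe functional of $\mathbb S^n_\beta$ defines a metric of constant sectional curvature off the edge, with Yamabe quotient $\beta^{2/n}Y(\mathbb S^n)$. In particular there is no Yamabe minimizer for any $\beta>1$.
\end{corollary}

It is natural to ask whether variable curvature can be allowed, as it is in \cite{BC}. On domains of $\R^3$ the inequality holds for $-\Delta u=\kappa Ku^p$ under a $C^1$ bound and a positive lower bound on $K$, see \cite{CL}. At an edge of positive order the answer is negative in every dimension $n\geq 3$.

\begin{theorem}\label{thm:K}
Let $\beta>1$ and $q\in\Sigma$. There are smooth functions $K_j$, each equal to $1$ near $\Sigma$, and solutions of $-\Delta u_j=\kappa K_ju_j^p$ in $B_1(q)\subset X_\beta$, such that
\[
\|K_j-1\|_{C^{n-2}}\to0\qquad\text{and}\qquad\Big(\sup_{B_{1/2}(q)}u_j\Big)\cdot\Big(\inf_{B_1(q)}u_j\Big)\to\infty .
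\]
\end{theorem}

We do not treat backgrounds that are not conformally flat. Theorem \ref{thm:H} is local, however, and it applies to polyhedra of constant curvature through conformal charts (see the end of Section \ref{sec:H}). This gives a global bound.

\begin{corollary}\label{cor:vol}
Let $M$ be a compact admissible complex of spherical simplices of dimension $n\ge3$, for instance a spherical cone-manifold with arbitrary angles. The solutions of the Yamabe equation $-\Delta u+\frac\kappa4u=\kappa u^p$ on $M$ are bounded in $W^{1,2}(M)$ and satisfy $\max_Mu\cdot\min_Mu\le C$.
\end{corollary}

The plan is the following. Section \ref{sec:cone} contains the estimates on a cone. Theorems \ref{thm:H} and \ref{thm:P} are proved in Section \ref{sec:H}, Theorem \ref{thm:L} in Section \ref{sec:L}, Theorem \ref{thm:Q} in Section \ref{sec:Q} and Theorem \ref{thm:K} in Section \ref{sec:K}. The Appendix gives a formula for the Green function of $X_\beta$.

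\section{A priori estimates on a cone}\label{sec:cone}

Each point of $X$ has a neighbourhood isometric to a ball about the vertex of a polyhedral cone, its tangent cone. We call a ball \emph{good} if it is any ball of a tangent cone, or a sufficiently small ball centred in a fixed compact subset of $X$. Good balls of radius $s$ have volume $\asymp s^n$ and satisfy a scale invariant Poincar\'e inequality. The linear theory therefore takes its usual form, see \cite[Chapters 5--7]{EF} and \cite{PS}. We use the following facts.
\begin{itemize}
\item On good balls, $\|\psi\|_{p+1}\le C\|\nabla\psi\|_2$ for $\psi$ of compact support.
\item On good balls, nonnegative solutions of $-\Delta\varphi=V\varphi$ with $V\in L^t$, $t>n/2$, satisfy the scale invariant local maximum, Harnack and H\"older estimates.
\item Nonnegative superharmonic functions satisfy the weak Harnack inequality and the strong maximum principle.
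\item If $\om_1\Subset\om_2\Subset\om$ and $\om_2$ is connected, the Green function of $\om_2$ is $\asymp d^{2-n}$ on $\om_1\times\om_1$.
\end{itemize}
(We ignore the case of a compact $\om=X$, in which \eqref{Y} has no solution.) By the last two facts, for every nonempty open $\om_1\Subset\om$ the solutions of \eqref{Y} satisfy
\begin{equation}\label{weak}
\int_{\om_1}(u+u^p)\le C\inf_{\om_1}u .
\end{equation}
In particular, the infima of $u$ over any two such sets are comparable.

The first lemma is the classical estimate for stable solutions \cite{CR,F}. Its proof needs no smoothness.

\begin{lemma}\label{lem:stable}
Let $u$ be a solution in a good ball $B_s(x)$, and assume that
\begin{equation}\label{stab}
\kappa p\int u^{p-1}\psi^2\le\int|\nabla\psi|^2
\end{equation}
for all bounded $\psi\in W^{1,2}$ with compact support in $B_s(x)$. Then
\[
\sup_{B_{s/2}(x)}u\le Cs^{-a},\qquad \sup_{B_{s/4}(x)}u\le C\inf_{B_{s/4}(x)}u .
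\]
\end{lemma}

\begin{proof}
Rescale so that $s=1$, and let $\zeta$ be a Lipschitz cut-off. Testing \eqref{Y} with $u^p\zeta^2$ and using Young's inequality, we get for every $\tau>0$
\[
\int|\nabla(u^{\frac{p+1}2}\zeta)|^2\le\Big(\frac{(p+1)^2}{4p}+\tau\Big)\kappa\int u^{2p}\zeta^2+C_\tau\int u^{p+1}|\nabla\zeta|^2 .
\]
Since $(p+1)^2/4p<p$, this and \eqref{stab} give $\int u^{2p}\zeta^2\le C\int u^{p+1}|\nabla\zeta|^2$. Take $\zeta=\eta^{2p/(p-1)}$, where $\eta$ is a cut-off equal to $1$ on $B_{3/4}(x)$. H\"older's inequality then yields $\int_{B_{3/4}(x)}u^{2p}\le C$. So the potential $\kappa u^{p-1}$ is bounded in $L^{(n+2)/2}$, and both conclusions follow from the linear theory.
\end{proof}

For the rest of this section $\cC$ is a tangent cone with vertex $o$. We write $|x|=d(x,o)$ and $B_s=B_s(o)$, and $x\mapsto sx$ denotes the dilation. The link $Z=\partial B_1$ is connected, by admissibility. With $t=\log|x|$, the function $v=|x|^au$ is a weak solution of
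\begin{equation}\label{cyl}
-v_{tt}-\Delta_Zv+a^2v=\kappa v^p
\end{equation}
on a subset of $\R\times Z$. This equation is invariant under translations and reflections in $t$. Hence $s^au(sx)$ is again a solution, and so is, away from $o$, the Kelvin transform
\[
u_\lm(x)=\Big(\frac\lm{|x|}\Big)^{n-2}u\Big(\frac{\lm^2}{|x|^2}x\Big).
\]
For a solution $u$ in a neighbourhood of $\overline B_R$ we define
\[
\bar\lm(u,R)=\sup\big\{\mu\le R:\ u_\lm\le u\text{ in }\overline B_R\setminus B_\lm\text{ for all }0<\lm<\mu\big\}.
\]

\begin{lemma}\label{lem:ms}
The number $\bar\lm=\bar\lm(u,R)$ is positive, and the following hold with $C=C(\cC)$.
\begin{itemize}
\item[(a)] If $\bar\lm<R$, then $u_{\bar\lm}=u$ at some point of $\partial B_R$.
\item[(b)] $|x|^au$ is nondecreasing along rays in $B_{\bar\lm}$.
\item[(c)] $\sup_{B_{\bar\lm/2}}u\le C\bar\lm^{-a}$ and $\sup_{B_{\bar\lm/4}}u\le C\inf_{B_{\bar\lm/4}}u$.
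\end{itemize}
\end{lemma}

\begin{proof}
Let $A_\lm=B_R\setminus\overline B_\lm$. If $u_\lm\le u$ on $\partial B_R$, then $\varphi=(u_\lm-u)^+$ belongs to $W^{1,2}_0(A_\lm)$, and
\[
\int|\nabla\varphi|^2\le\kappa p\int u_\lm^{p-1}\varphi^2\le C\Big(\int_{\{\varphi>0\}}u_\lm^{p+1}\Big)^{2/n}\int|\nabla\varphi|^2 .
\]
So $\varphi=0$ whenever $\int_{\{\varphi>0\}}u_\lm^{p+1}$ is small. As $\lm\to0$ we have $u_\lm\to0$ on $\partial B_R$ and $\int_{A_\lm}u_\lm^{p+1}\le\int_{B_\lm}u^{p+1}\to0$. Hence $\bar\lm>0$.

Suppose that $\bar\lm<R$ and that $u_{\bar\lm}<u$ on $\partial B_R$. The function $u-u_{\bar\lm}$ is nonnegative and superharmonic in $A_{\bar\lm}$, so it is positive there. For $\lm$ near $\bar\lm$ we then still have $u_\lm<u$ on $\partial B_R$, and the set $\{\varphi>0\}$ has small measure. Thus $\varphi=0$, against the definition of $\bar\lm$. This proves (a).

For $s_1<s_2<\bar\lm$, the inequality $u_\lm\le u$ on $\partial B_{s_2}$ with $\lm^2=s_1s_2$ gives (b).

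By (b), for $s>1$ the function $h(x)=s^au(sx)-u(x)$ is nonnegative in $B_{\bar\lm/s}$. By convexity it satisfies $-\Delta h\ge\kappa pu^{p-1}h$. Since $h(o)>0$, it is positive. Testing with $\psi^2/h$ gives \eqref{stab} in $B_{\bar\lm/s}$. We let $s\to1$ and obtain (c) from Lemma \ref{lem:stable}.
\end{proof}

The next alternative is the heart of Theorem \ref{thm:H}.

\begin{lemma}\label{lem:alt}
Let $u$ be a solution in a neighbourhood of $\overline B_1$, let $m=\min_{\overline B_1}u$ and let $|x|\le1/8$. Then, with $C=C(\cC)$, either $m\,u(x)\le C$, or $x\ne o$ and
\begin{equation}\label{alt}
m\le C|x|^{n-2}\inf_{B_{2|x|}}u .
\end{equation}
\end{lemma}

\begin{proof}
Put $\lm=\bar\lm(u,1)$. If $\lm\ge1/4$, then $m\le u(x)\le C$ by Lemma \ref{lem:ms}(c). So let $\lm<1/4$. The inversion maps $\partial B_1$ into $B_{\lm/4}$. Hence (a) and (c) give
\begin{equation}\label{mbound}
m\le\lm^{n-2}\sup_{B_{\lm/4}}u\le C\lm^{n-2}\inf_{B_{\lm/4}}u\le C\lm^a .
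\end{equation}
If $|x|\le\lm/2$, then $u(x)\le C\lm^{-a}$, and so $m\,u(x)\le C$.

If $|x|>\lm/2$, then $s=8|x|$ lies in $(4\lm,1]$. On $\partial B_s$ we have, by \eqref{mbound},
\[
u\ge u_\lm\ge(\lm/s)^{n-2}\inf_{B_{\lm/4}}u\ge C^{-1}ms^{2-n}.
\]
Since $u$ is superharmonic, the same lower bound holds in $B_s$. This is \eqref{alt}.
\end{proof}

\section{The proof of Theorems \ref{thm:H} and \ref{thm:P}}\label{sec:H}

\begin{proof}[Proof of Theorem \ref{thm:H}]
Say that $q\in X$ has property (H) if, for every small $s>0$, there are a neighbourhood $O$ of $q$ and a constant $C$ such that
\[
\sup_Ou\cdot\inf_{B_s(q)}u\le C\quad\text{for all solutions in }B_s(q).
\]
We prove (H) for the points of open $k$-simplices, by downward induction on $k=n,\dots,0$.

Let $q$ be such a point. Its tangent cone is $\cC=\R^k\times\cC'$, where $\cC'$ is a cone with vertex $o'$, reduced to a point if $k=n$. After a dilation we may assume that $u$ is a solution in $B_2\subset\cC$. Let $x=(y,x')\in B_{1/8}$. Translations in $\R^k$ are isometries, so we can apply Lemma \ref{lem:alt} with the vertex $q'=(y,o')$. Put $\ell=|x'|=d(x,q')$. We find that either $u(x)\inf_{B_2}u\le C$, or $\ell>0$ and
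\begin{equation}\label{ind}
\inf_{B_2}u\le C\ell^{n-2}\inf_{B_{2\ell}(q')}u .
\end{equation}
If $k=n$ then $\ell=0$, and the induction starts.

Now let $k<n$ and assume \eqref{ind}. The set $Z'=\{0\}\times\{|x'|=1\}$ is compact. Up to a dilation, each of its points has a neighbourhood isometric to a neighbourhood of a point of $X$ lying in an open simplex of dimension greater than $k$. By the inductive hypothesis and a finite covering,
\[
\sup_{Z'}\hat u\cdot\inf_{B_2}\hat u\le C\quad\text{for all solutions $\hat u$ in }B_2 .
\]
We apply this to $\hat u(\eta,\xi')=\ell^au(y+\ell\eta,\ell\xi')$ and get $u(x)\,\ell^{n-2}\inf_{B_{2\ell}(q')}u\le C$. By \eqref{ind}, again $u(x)\inf_{B_2}u\le C$. This proves (H) at $q$.

Fix $\om_0\Subset\om_1\Subset\om$. A finite covering of $\overline\om_0$ gives $\sup_{\om_0}u\cdot\inf_{\om_1}u\le C$, and the first inequality in \eqref{H} follows from \eqref{weak}. The same inequality on $\om_1$, together with \eqref{weak}, gives
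\[
\int_{\om_1}(u^2+u^{p+1})\le C\sup_{\om_1}u\cdot\inf_{\om_1}u\le C .
\]
Testing \eqref{Y} with $u\zeta^2$, for a cut-off $\zeta$, we then bound $\int_{\om_0}|\nabla u|^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:P}]
Fix connected open sets with $\om_0\Subset\om_1\Subset\om_2\Subset\om_3\Subset\om$. By Theorem \ref{thm:H} and \eqref{weak},
\begin{equation}\label{P1}
\ve\le C,\qquad u\le C\ve^{-a}\ \text{ in }\om_3,\qquad\int_{\om_3}u^p\le C\ve^a .
\end{equation}
If $\ve$ is larger than a fixed small number we may take $k=0$. So let $\ve$ be small.

For $\eta>0$ to be chosen, let $E=\{x\in\overline\om_2:u(x)\ge\eta\ve^{-a}\}$. Let $x_1,\dots,x_k$ be a maximal $\ve$-separated subset of $E$. Since $u^{p-1}\le C\ve^{-2}$, the linear Harnack inequality gives
\[
\int_{B_{\ve/2}(x_i)}u^p\ge C^{-1}\eta^p\ve^a .
\]
Hence $k\le C\eta^{-p}$. The lower bound for the Green function also gives $u\ge C^{-1}\eta^pU_{\ve,x_i}$ in $\om_0$ for each $i$. It remains to bound $u$ from above.

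Let $D(x)=\min\{s_0,d(x,x_1),\dots,d(x,x_k)\}$, with $s_0$ small and fixed. If $x\in\om_1$ and $D=D(x)\ge2\ve$, the ball $B_{D/2}(x)$ lies in $\om_2\setminus E$. Therefore $\int_{B_{D/2}(x)}u^{p+1}\le C\eta$, by \eqref{P1}. We fix $\eta$ so small that this and the Sobolev inequality imply \eqref{stab} in $B_{D/2}(x)$. Lemma \ref{lem:stable} then gives $u(x)^pD^n\le C\int_{\om_3}u^p$. Using \eqref{P1} also where $D<2\ve$, we obtain
\begin{equation}\label{P2}
u^p\le C\ve^a(\ve+D)^{-n}\quad\text{in }\om_1 .
\end{equation}

In $\om_1$ the function $u$ is the sum of the Green potential of $\kappa u^p$ and a harmonic function $h$ with $0\le h\le u$. By the Harnack inequality, $h\le C\ve^a$ in $\om_0$. Let $x\in\om_0$ and $s=(\ve+D(x))/2$. We use \eqref{P2} in $B_s(x)$, where $\ve+D\ge s$, and \eqref{P1} outside. This gives
\[
u(x)\le C\ve^a+C\int_{\om_1}d(x,\cdot)^{2-n}u^p\le C\ve^a+C\ve^as^{2-n},
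\]
which is the required bound.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:vol}]
Near any point of $M$ the metric is $ds^2+\sin^2s\,g_Z=\sin^2s\,(dt^2+g_Z)$, with $t=\log\tan(s/2)$. So $(\sin s)^au$ solves \eqref{cyl}. Equivalently, $(1+\cos s)^au$ solves \eqref{Y} near the vertex of the tangent cone, the vertex being removable because it has zero capacity. We apply Theorem \ref{thm:H} in finitely many such charts.
\end{proof}

\section{The proof of Theorem \ref{thm:L}}\label{sec:L}

The space $X_\beta$ is a cone about each point of $\Sigma$. We state the first lemma in a form which will also serve in Section \ref{sec:Q}. By convention $f_0=0$.

\begin{lemma}\label{lem:sym}
Take $o\in\Sigma$ as the vertex, and let $S\not\ni o$ be a finite set. Let $f>0$ solve $-\Delta f=\kappa'f^p$ in $X_\beta\setminus S$, with $\kappa'\ge0$. Suppose that there are $R_0$ and bounded numbers $\lm_R\ge0$, defined for large $R\in\N$, such that $f_{\lm_R}\le f$ in $\overline B_R\setminus B_{R_0}$, with equality at a point of $\partial B_R$. Then every limit point $\lm$ of $\lm_R$ is positive, and $f_\lm\equiv f$.
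\end{lemma}

\begin{proof}
By comparison with the harmonic function $|x|^{2-n}$, a positive superharmonic function outside a ball is at least $c|x|^{2-n}$ for large $|x|$. Along a subsequence, $R^{n-2}f_{\lm_R}\to\lm^{n-2}f(o)$ uniformly on $\partial B_R$. Evaluating at the points of equality, we see first that $\lm>0$. We also see that $f-f_\lm=o(R^{2-n})$ at those points. As $f-f_\lm$ is nonnegative and superharmonic for large $|x|$, it must vanish there. It vanishes identically by analyticity off $\Sigma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:L}]
The functions in the statement are standard bubbles in the flat coordinates $(y,w)$. They are bounded and $\Sigma$ has zero capacity, so they are solutions. Conversely, let $u$ be a solution on $X_\beta$.

\smallskip
\emph{Step 1: reduction to two variables.}
Take any $y\in\Sigma$ as the vertex. By Lemma \ref{lem:ms}(c), $\bar\lm(u,R)\le Cu(y)^{-1/a}$ for all $R$. Lemmas \ref{lem:ms} and \ref{lem:sym} give a radius $\lm(y)>0$ such that $u$ equals its Kelvin transform in $\partial B_{\lm(y)}(y)$. Moreover $d(\cdot,y)^au$ is nondecreasing along rays in that ball. In particular $u\le C(1+|x|)^{2-n}$.

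Regard $\{(y,r):r>0\}$ as the hyperbolic space $\Hy^{n-1}$. Then $r^{-2}g_\beta$ is the product metric of $\Hy^{n-1}\times(\R/2\pi\beta\mathbb Z)$. Our inversions fix $\theta$, act on $\Hy^{n-1}$ as reflections, and preserve $v=r^au$. The function $v|_{\theta=0}$ tends to zero at infinity in $\Hy^{n-1}$, so its maximum set is compact. The circumcentre of this set is fixed by all our reflections. After a translation and a dilation it is the point $(0,1)$, which means that $\lm(y)^2=1+|y|^2$.

Our reflections are thus dense among those fixing $(0,1)$. Hence $v$ depends only on $\theta$ and on the hyperbolic distance $\rho$ from $(0,1)$. We may write
\[
V:=u^{-1/a}=r\,W(\xi,\theta),\qquad \xi=\cosh\rho=\frac{1+|y|^2+r^2}{2r}.
\]
From now on $\theta$ runs over $\R$. On $r=1$ we have $\xi=1+|y|^2/2$, and $V$ is analytic and radial in $y$. So $W$ is analytic on $[1,\infty)\times\R$.

The monotonicity on $\{y=0,\ r<1\}$ gives $W_\xi\ge0$. Now $V_{y_1}=y_1W_\xi$, and $u_{y_1}\not\equiv0$ solves the linearized equation off $\Sigma$. The strong maximum principle and Hopf's lemma in $\{y_1>0\}$ show that $W_\xi>0$ on $[1,\infty)\times\R$.

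\smallskip
\emph{Step 2: the function $F$.}
Write $w=w_1+iw_2$. Rotations in the planes $(y_1,w_1)$ and $(y_1,w_2)$ show that $wu_{y_1}-y_1(u_{w_1}+iu_{w_2})$ also solves the linearized equation. Using $V_r=W+(r-\xi)W_\xi$, we find that its quotient by $u_{y_1}$ is
\begin{equation}\label{F}
F=e^{i\theta}\Big(\xi-\frac{W+iW_\theta}{W_\xi}\Big).
\end{equation}
It follows that $\operatorname{div}(u_{y_1}^2\nabla F)=0$. In the product metric the weight becomes $(r^au_{y_1})^2=v_\rho^2\omega_1^2$, where $\omega_1=y_1/(r\sinh\rho)$ depends only on the angular variables of $\Hy^{n-1}$. Therefore
\begin{equation}\label{Feq}
\partial_\rho(\sigma F_\rho)+\partial_\theta(\sigma F_\theta)=0,\qquad \sigma=v_\rho^2\sinh^{n-2}\rho=v_\xi^2\sinh^n\rho .
\end{equation}
We view $F$ as an analytic function of $(\rho,\theta)\in\R^2$, even in $\rho$. It satisfies
\begin{equation}\label{qp}
F(\rho,\theta+2\pi\beta)=e^{2\pi i\beta}F(\rho,\theta).
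\end{equation}

We next compute $F_\theta$ on the axis $\rho=0$. Equation \eqref{Y} reads $V\Delta V=\frac n2(|\nabla V|^2+4)$. At $y=0$, $r=1$ this becomes
\[
(n-1)W_\xi+W+W_{\theta\theta}=nP,\qquad P:=\frac{W^2+W_\theta^2+4}{2W}.
\]
Set $\delta(\theta)=(W_\xi-P)|_{\xi=1}$. On the axis we then have
\[
W+W_{\theta\theta}=W_\xi-n\delta,\qquad P_\theta=\frac{W_\theta}W(W+W_{\theta\theta}-P)=-(n-1)\frac{W_\theta}W\,\delta .
\]
Differentiating \eqref{F} and using $W_{\xi\theta}=\delta'+P_\theta$, we get on the axis
\begin{equation}\label{axis}
\begin{aligned}
W_\xi^2F_\theta&=e^{i\theta}\big[in\delta W_\xi+(W+iW_\theta)W_{\xi\theta}\big]\\
&=e^{i\theta}(W+iW_\theta)\big(\delta'+b_1\delta+ib_2\delta\big),
\end{aligned}
\end{equation}
where $b_1$ is real and $b_2=nWW_\xi/(W^2+W_\theta^2)>0$.

\smallskip
\emph{Step 3: the behaviour of $F$ at the edge.}
We have $v=e^{-a\rho}u(0,e^{-\rho},\theta)$. H\"older continuity at the origin $o$ and scaled interior estimates give, for some $\gamma\in(0,1)$,
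\[
u(0,e^{-\rho},\theta)=u(o)+O(e^{-\gamma\rho})\quad\text{as }\rho\to\infty,
\]
together with the derivatives in $(\rho,\theta)$. So $\sigma$ tends to a positive constant and $\nabla\log\sigma=O(e^{-\gamma\rho})$. Also $(W+iW_\theta)/W_\rho=1+O(e^{-\gamma\rho})$, whence $F=O(e^{(1-\gamma)\rho})$.

Suppose that $F=O(e^{\mu\rho})$ for some $\mu$. By \eqref{Feq} we have $\nabla F=O(e^{\mu\rho})$, and then $F_{\rho\rho}+F_{\theta\theta}=O(e^{(\mu-\gamma)\rho})$. By \eqref{qp}, the Fourier series of $F$ in $\theta$ has frequencies $\nu\in1+\beta^{-1}\mathbb Z$. Choose $\mu'\in(\mu-\gamma,\mu-\gamma/2)$ different from all $\pm\nu$. Separation of variables shows that $F$ is, up to $O(e^{\mu'\rho})$ in $C^1$, a finite combination of the functions $e^{\pm\nu\rho}e^{i\nu\theta}$ with growth exponent in $(\mu',\mu]$. For $\nu=0$, which is a frequency only if $\beta\in\N$, these functions are $1$ and $\rho$.

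Starting from $\mu=1-\gamma$ and repeating finitely many times, we arrive at one of two expansions, both valid in $C^1$ and uniformly in $\theta$:
\begin{align}
F&=e^{\nu\rho}\big(Ae^{i\nu\theta}+Be^{-i\nu\theta}+o(1)\big),&&0<\nu<1,\quad(A,B)\ne(0,0),\label{caseA}\\
F&=A+B\rho+O(e^{-\gamma'\rho}),&&\gamma'>0,\quad A=B=0\text{ if }\beta\notin\N.\label{caseB}
\end{align}

\smallskip
\emph{Step 4: the expansion \eqref{caseA} is impossible.}
Assume \eqref{caseA} and let $h=\re(e^{-i\tau}F)$. For $\tau\in\R$ outside a countable set,
\begin{equation}\label{gradh}
h_\rho+ih_\theta=e^{\nu\rho}\big(A'e^{-i\nu\theta}+o(1)\big)\quad\text{as }\rho\to\infty,\qquad A'\ne0 .
\end{equation}
In particular $h$ is not constant.

We claim that the critical points of $h$ in $\R^2$ are isolated, and that $\nabla h$ has index at most $-1$ at each of them. Let $H$, of degree $m\ge2$, be the first nonconstant homogeneous term in the Taylor series at a critical point. Off the axis, $H$ is harmonic by \eqref{Feq}. On the axis, $H$ is even in $\rho$ and solves $H_{\rho\rho}+\frac n\rho H_\rho+H_{\theta\theta}=0$. It is then a zonal harmonic of $\R^{n+2}$, given by a Gegenbauer polynomial with $m$ simple zeros in $(-1,1)$. In both cases $H$ has exactly $2m$ zeros on the unit circle, all simple. So $\nabla H$ vanishes only at the origin and has index $1-m$. This proves the claim.

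Since $h_\rho=0$ on the axis, the claim and \eqref{axis} show that $\delta\not\equiv0$. Being analytic, $\delta$ has at most countably many zeros. Put
\[
\vartheta(\theta)=\theta+\arctan(W_\theta/W)|_{\xi=1}-\tau .
\]
We fix $\tau$ so that \eqref{gradh} holds and $\cos\vartheta\ne0$ at every zero of $\delta$. By \eqref{axis}, $h_\theta(0,\theta)$ is a positive multiple of
\[
Q=(\delta'+b_1\delta)\cos\vartheta-b_2\delta\sin\vartheta .
\]

Let $I$ be a compact interval on which $\vartheta$ passes from $(l-\frac12)\pi$ to $(l+\frac12)\pi$, $l\in\mathbb Z$, and stays strictly between these values in the interior. The function $(-1)^lQ$ equals $b_2\delta\ne0$ at the left end of $I$ and $-b_2\delta\ne0$ at the right end. At a zero of $\delta$ in $I$ it has the sign of $\delta'$. If $(-1)^lQ$ were positive on $I$, then $\delta$ would pass from a positive to a negative value while having positive derivative at each zero. This is absurd, and so is the case of negative sign. Hence $h$ has a critical point on the axis in the interior of $I$.

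As $\vartheta-\theta$ is bounded, a segment of the axis of length $L$ contains at least $L/\pi-C$ critical points. Consider a rectangle $\mathcal R=[-R,R]\times[\theta_1,\theta_1+L]$ with no critical point on its boundary. We have shown that
\begin{equation}\label{deg}
\deg(\nabla h,\partial\mathcal R)\le-L/\pi+C .
\end{equation}

We now compute this degree on the boundary. Fix $R$ so large that the error in \eqref{gradh} is less than $|A'|/2$. Fix $\theta_1$ so that $\nabla h\ne0$ on $[-R,R]\times\{\theta_1\}$. Take $L=2\pi\beta j$, with integers $j\to\infty$ such that $e^{2\pi i\beta j}\to1$. By \eqref{qp}, $h(\cdot,\cdot+L)\to h$ in $C^1_{\rm loc}$, so the contributions of the sides $\theta=\theta_1$ and $\theta=\theta_1+L$ cancel in the limit. By \eqref{gradh} and evenness, each of the sides $\rho=\pm R$ changes the argument of $\nabla h$ by $-\nu L+O(1)$. The degree is thus $-\nu L/\pi+O(1)$. This contradicts \eqref{deg}, because $\nu<1$.

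\smallskip
\emph{Step 5: conclusion.}
So \eqref{caseB} holds. If $\beta\in\N$, the flux $\int_0^{2\pi\beta}\sigma F_\rho\,d\theta$ does not depend on $\rho$ and vanishes at $\rho=0$. Hence $B=0$ in all cases. We multiply \eqref{Feq} by $\overline F$ and integrate over $(0,\infty)\times(0,2\pi\beta)$. The boundary terms vanish or cancel, by \eqref{caseB} and \eqref{qp}. Thus $F$ is a constant $w_0$, and $w_0=0$ unless $\beta\in\N$.

Let $E=\xi-\re(w_0e^{-i\theta})$. By \eqref{F}, $W=W_\xi E$ and $W_\theta=W_\xi E_\theta$. So $E>0$, which forces $|w_0|<1$, and $W/E$ is constant. With $\ve^2=1-|w_0|^2$, this says that $V$ is a multiple of $\ve^2+|y|^2+|w-w_0|^2$. The equation for $V$ shows that the factor is $1/\ve$.
\end{proof}

\section{The proof of Theorem \ref{thm:Q}}\label{sec:Q}

Let $\Gamma_\beta$ be the Green function of $X_\beta$, normalized so that $\Gamma_\beta\sim d^{2-n}$ at a pole off $\Sigma$. For two points of the circle $\mathbb T=\{y=0,\ r=1\}$ whose angles differ by $\theta\in(0,2\pi\beta)$, we denote its value by $\gamma_\beta(\theta)$. For $z\in\mathbb T$ we define $m_\beta$ by
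\[
\Gamma_\beta(x,z)=d(x,z)^{2-n}+m_\beta+o(1)\quad\text{as }x\to z.
\]
The following lemma is proved in the Appendix.

\begin{lemma}\label{lem:G}
The function $\gamma_\beta$ is strictly convex on $(0,2\pi\beta)$, and $m_\beta$ has the sign of $1-\beta$.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{thm:Q}]
We apply Theorem \ref{thm:P} in a ball about $q$. By Theorem \ref{thm:H}, $\ve_j\to0$. We pass to subsequences freely, so that the number of points is fixed and each point converges. At least one of them tends to $q$. On a smaller ball $B$, its bubble dominates the constant term and the bubbles whose centres have other limits. Of two points at distance $O(\ve_j)$ we keep only one. We thus obtain
\begin{equation}\label{prof}
u_j\asymp\sum_{i=1}^kU_{\ve_j,x_j^i}\ \text{ in }B,\qquad x_j^i\to q,\qquad d(x_j^i,x_j^l)/\ve_j\to\infty\ \text{ for }i\ne l .
\end{equation}
Let $y_j\in\Sigma$ be the point nearest to $x_j^1$, and let $\ell_j=\max_id(x_j^i,y_j)$, so that $\ell_j\to0$.

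If $\ell_j=O(\ve_j)$, then $k=1$ and (i) holds. Rescaled by $\ve_j$ about $y_j$, the functions $u_j$ converge to a solution on $X_\beta$. By Theorem \ref{thm:L} and dominated convergence, the concentrated volume is $\beta\Lambda$.

From now on $\ell_j/\ve_j\to\infty$. Translate $y_j$ to the origin and set
\[
\hat u_j(x)=\ell_j^au_j(\ell_jx),\qquad\hat\ve_j=\ve_j/\ell_j,\qquad G_j=\hat\ve_j^{-a}\hat u_j .
\]
Then $-\Delta G_j=\kappa\hat\ve_j^2G_j^p$. Let $S$ be the set of limits of the points $x_j^i/\ell_j$. By \eqref{prof}, $G_j$ converges locally uniformly in $X_\beta\setminus S$ to a harmonic function
\[
G\asymp\sum_{z\in S}d(\cdot,z)^{2-n}.
\]

\smallskip
\emph{Step 1: the bubbles lie on one circle.}
Take any $y\in\Sigma\setminus S$ as the vertex. By Lemma \ref{lem:ms}(c), $\bar\lm(\hat u_j,R)\le2d(y,S)+o(1)$. Along a diagonal subsequence, $\bar\lm(\hat u_j,R)\to\lm_R$ for all large $R\in\N$. Passing to the limit in Lemma \ref{lem:ms}(a), we see that $G$ satisfies the hypotheses of Lemma \ref{lem:sym}. So $G_\lm\equiv G$ for a limit point $\lm>0$ of $\lm_R$, and $S$ is invariant under the inversion in $\partial B_\lm(y)$.

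By Lemma \ref{lem:ms}(b), $d(\cdot,y)^aG$ is nondecreasing along rays in $B_\lm(y)\setminus S$. Hence $G$ has no pole in $B_\lm(y)$, and therefore $S\subset\partial B_\lm(y)$. All points of $S$ are thus equidistant from each $y\in\Sigma\setminus S$, so they have the same coordinates $(y,r)$. By our normalization, $S\subset\mathbb T$.

Moreover, distinct points $x_j^i/\ell_j$ have distinct limits. Otherwise we rescale a maximal group of points with a common limit by its diameter. The limit space is then $\R^n$, and the limit function has at least two poles. Now every point other than a pole can serve as the vertex, and the argument above makes the poles equidistant from all such points. This is absurd.

So $S=\{z_1,\dots,z_k\}$, with angles $\theta_1<\dots<\theta_k<\theta_1+2\pi\beta$. By B\^ocher's theorem and the maximum principle, $G=\sum_i\mu_i\Gamma_\beta(\cdot,z_i)$ with $\mu_i>0$.

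\smallskip
\emph{Step 2: the balancing conditions.}
In Euclidean coordinates centred at $z_i$, write $G=\mu_i|x|^{2-n}+H_i$ with $H_i$ harmonic. On a small sphere $\{|x|=s\}$ with outer normal $\mathbf n$, the Pohozaev identities for $u=\hat u_j$ are
\[
\int\big(u_{\mathbf n}\nabla u-e(u)\,\mathbf n\big)=0,\qquad\int\big(a\,uu_{\mathbf n}+s\,u_{\mathbf n}^2-s\,e(u)\big)=0,
\]
where $e(u)=\frac12|\nabla u|^2-\frac\kappa{p+1}u^{p+1}$. We divide by $\hat\ve_j^{2a}$, let $j\to\infty$ and then let $s\to0$. The terms with $u^{p+1}$ disappear, and we obtain $\nabla H_i(0)=0$ and $H_i(0)=0$.

For $\phi$ in the convex set $\{\phi_1<\dots<\phi_k<\phi_1+2\pi\beta\}$, define the interaction matrix (compare \cite{BLR})
\[
M(\phi)_{ii}=m_\beta,\qquad M(\phi)_{il}=\gamma_\beta(|\phi_i-\phi_l|)\quad(i\ne l),
\]
and let $\Phi(\phi)=\mu\cdot M(\phi)\mu$. The conditions $H_i(0)=0$ say that $M(\theta)\mu=0$. The regular part of $\Gamma_\beta(\cdot,z_i)$ is even in the angle measured from $z_i$. Hence the angular components of the conditions $\nabla H_i(0)=0$ say that $\nabla\Phi(\theta)=0$.

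\smallskip
\emph{Step 3: there is only one balanced configuration.}
By Lemma \ref{lem:G}, $\Phi$ is convex, and strictly convex modulo the direction $(1,\dots,1)$. So $\theta$ is its only minimum point up to such translations, and the minimum is $\Phi(\theta)=0$.

The matrix $M(\theta)$ has positive off-diagonal entries and a positive null vector. By the Perron--Frobenius theorem, $0$ is its largest eigenvalue and is simple. Let
\[
\theta^+=(\theta_2,\dots,\theta_k,\theta_1+2\pi\beta).
\]
The matrix $M(\theta^+)$ is obtained from $M(\theta)$ by a cyclic permutation of the indices. So it is negative semidefinite, and $\Phi(\theta^+)\le0$. Therefore $\theta^+-\theta$ is a multiple of $(1,\dots,1)$, that is, the points $z_i$ are equally spaced. By simplicity of the eigenvalue, all $\mu_i$ are equal.

It follows that $G$ descends to the quotient $X_{\beta/k}$, where it is a multiple of the Green function. The condition $H_1(0)=0$ now reads $m_{\beta/k}=0$. By Lemma \ref{lem:G}, $\beta=k$. This proves (ii), with $r_j=\ell_j$.

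Finally, rescaled by $\ve_j$ about any $x_j^i$, the functions $u_j$ converge to a solution on $\R^n$, which has volume $\Lambda$. By \eqref{prof} no volume is carried elsewhere. The total is $k\Lambda=\beta\Lambda$.
\end{proof}

\section{The proof of Theorem \ref{thm:K}}\label{sec:K}

\begin{proof}
We may take $q$ to be the origin. Fix $R>2$ and $z\in\mathbb T$. Let $D=B_{1/2}(z)$, which is a Euclidean ball, and let $\cG$ be the inverse of $-\Delta$ on $X_\beta$. Its kernel is a multiple of $\Gamma_\beta$ and is at most $Cd^{2-n}$. By Lemma \ref{lem:G}, $m=-m_\beta$ is positive. Put
\[
U=U_{\ve,z},\qquad f=\kappa U^p\mathbf 1_D,\qquad u_0=\cG f+m\ve^a .
\]
On $D\times D$ the kernel $\Gamma_\beta-d^{2-n}$ is smooth up to the boundary. In $\R^n$, the bubble $U$ is the Newtonian potential of $\kappa U^p$, and the complement of $D$ contributes $O(\ve^{a+2})$ to it. Hence, as $\ve\to0$,
\begin{equation}\label{K1}
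\ve^{-a}(u_0-U)\to H:=\Gamma_\beta(\cdot,z)-d(\cdot,z)^{2-n}+m\quad\text{uniformly in }D,
\end{equation}
and $H(z)=0$. Also $u_0\ge m\ve^a$ everywhere, and $u_0\le C\ve^a$ outside $D$.

Let $\chi=\chi_0(d(\cdot,z)/L\ve)$, where $0\le\chi_0\le1$ is smooth, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. On the set $\{\varphi\in C(\overline B_R):\|\varphi\|_\infty\le m/2\}$ consider the map
\[
T\varphi=\ve^{-a}\cG\big[\mathbf 1_{B_R}\,\chi\,\big(\kappa(u_0+\ve^a\varphi)^p-f\big)\big].
\]
The function $(u_0+\ve^a\varphi)^{p-1}$ is at most $C\ve^2d(\cdot,z)^{-4}$ in $D$ and at most $C\ve^2$ outside $D$. So the Lipschitz constant of $T$ is at most $CL^{-2}+C\ve^2R^2$. We fix $L$ so that this is less than $1/2$ for small $\ve$.

By \eqref{K1}, $\ve^{-a}|u_0^p-U^p|\le CU^{p-1}\big(d(\cdot,z)+o(1)\big)$ in $D$. It follows that $\|T0\|_\infty\to0$. Thus $T$ has a fixed point $\varphi$ with $\|\varphi\|_\infty\to0$. The function $u=u_0+\ve^a\varphi$ is positive and solves $-\Delta u=\kappa Ku^p$ in $B_R$, where
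\[
K=\chi+(1-\chi)(U/u)^p .
\]
In particular $K=1$ outside $B_{2L\ve}(z)$.

Let $\psi(x)=\ve^{-a}(u-U)(z+\ve x)$ and $U_1=(1+|x|^2)^{-a}$. Since $H(z)=0$, we have $\psi\to0$ uniformly for $|x|\le3L$. Moreover
\[
-\Delta\psi=\kappa\,\chi_0(|x|/L)\,\ve^{2-n}\big((U_1+\ve^{n-2}\psi)^p-U_1^p\big).
\]
By elliptic estimates, all derivatives of $\psi$ tend to zero for $|x|\le2L$. As $(u/U)(z+\ve x)=1+\ve^{n-2}\psi/U_1$, we conclude that $\|K-1\|_{C^{n-2}}\to0$ as $\ve\to0$. On the other hand $u(z)\inf_{B_R}u\ge m/4$ for small $\ve$.

The function $R^au(Rx)$ solves the equation in $B_1$ with curvature $K(Rx)$. For this function the product in the statement is at least $R^{n-2}m/4$. It suffices to take $R=j$ and then $\ve=\ve_j$ small enough.
\end{proof}

\section{Appendix}

\begin{proof}[Proof of Lemma \ref{lem:G}]
The conformal Laplacian of $\Hy^{n-1}\times(\R/2\pi\beta\mathbb Z)$ is
\[
(-\Delta_{\Hy^{n-1}}-a^2)-\partial_\theta^2 .
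\]
Since $\Sigma$ has zero capacity, its minimal positive Green function is $c_n(rr')^a\Gamma_\beta$. This function is also the integral in time of the product of the heat kernels of the two summands.

The operator $-\Delta_{\Hy^{n-1}}-a^2$ has purely continuous spectrum $[0,\infty)$. Its heat kernel on the diagonal at time $s$ is therefore $\int_0^\infty e^{-st^2}d\mathfrak m_0(t)$, for a positive measure $\mathfrak m_0$ on $(0,\infty)$. The Green function of $-\partial_\theta^2+t^2$ on the circle is $\cosh t(\pi\beta-\theta)/(2t\sinh t\pi\beta)$. By Tonelli's theorem there is a nonzero positive measure $\mathfrak m$, depending only on $n$, such that
\[
\gamma_\beta(\theta)=\int_0^\infty\frac{\cosh t(\pi\beta-\theta)}{\sinh t\pi\beta}\,d\mathfrak m(t),\qquad0<\theta<2\pi\beta .
\]
This function is strictly convex.

For small $\theta$, the value of $d^{2-n}$ at two points of $\mathbb T$ with angular difference $\theta$ is $\gamma_1(\theta)$. The integrand above equals $\coth(t\pi\beta)\cosh t\theta-\sinh t\theta$. Hence
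\[
m_\beta=\lim_{\theta\to0}\big(\gamma_\beta(\theta)-\gamma_1(\theta)\big)=\int_0^\infty(\coth t\pi\beta-\coth t\pi)\,d\mathfrak m(t),
\]
which has the sign of $1-\beta$.
\end{proof}

\end{document}
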